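\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rank}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bL}{\mathbf{L}}

\title[Point-primitive hexagons and octagons]{Large point-primitive generalised hexagons and octagons are classical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

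\begin{abstract}
We prove that, with at most finitely many exceptions, a finite thick generalised hexagon or octagon admitting a point-primitive group of automorphisms is classical. Nothing is assumed about the action on lines or on flags. In particular, this determines all but finitely many of the hexagons and octagons that are primitive-basic pregeometries. The main new tool is an analogue of Baer's theorem on involutions of projective planes, valid for every finite thick generalised hexagon and octagon.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Generalised polygons were introduced by Tits~\cite{T59} in 1959 as geometric models for the groups of Lie type of rank two, and they later became standard residues in Buekenhout's diagram geometry~\cite{B79}. Giudici, Li, Pearce and Praeger~\cite{GLPP} proposed studying symmetric incidence geometries through those which have no non-degenerate proper quotient. These \emph{primitive-basic} geometries are the ones whose group is primitive on the elements of each type. The question behind their work is whether the basic geometries form a manageable class, with the geometries of the simple groups as a natural part of it.

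Without a geometric hypothesis the class is very large, since every O'Nan--Scott type occurs in unbounded rank~\cite{GPP}. For finite thick buildings, however, one expects the geometries of the simple groups to be essentially the only examples. By the theorems of Tits~\cite{T74} and of Feit and Higman~\cite{FH}, this is a question about projective planes and generalised quadrangles, hexagons and octagons. Kantor~\cite{K} proved that a point-primitive plane is Desarguesian or has a prime number of points. For quadrangles, a group that is primitive on points and on lines is almost simple~\cite{BGMRS}, and Burness, Feng and Lu~\cite{BFL} have recently completed the classification when the group is also flag-transitive.

This paper concerns hexagons and octagons. The \emph{classical} ones are those associated with $G_2(q)$, ${}^3D_4(q)$ and ${}^2F_4(q)$, together with their duals, and they are expected to be the only point-primitive examples. Buekenhout and Van Maldeghem~\cite{BVM} characterised them by distance-transitivity. Schneider and Van Maldeghem~\cite{SVM} proved that a flag-transitive group which is primitive on points and lines is almost simple of Lie type, and Bamberg, Glasby, Popiel, Praeger and Schneider~\cite{BGPPS} reached the same conclusion from point-primitivity alone. Since then the groups of Lie type have been examined one family at a time. Morgan and Popiel~\cite{MP} dealt with the Suzuki and Ree groups, and Glasby, Pierro and Praeger~\cite{GlPP} obtained partial results for the linear groups. We treat all the remaining families together.

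\begin{theorem}\label{main}
There is a constant $v_0$ with the following property. Let $\Gamma$ be a finite thick generalised hexagon or octagon with more than $v_0$ points, and let $G\leq\Aut\Gamma$ be primitive on points. Then the socle of $G$ is $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$ for some $q$, and $\Gamma$ is classical.
\end{theorem}

We have not computed $v_0$, so the existence of small exceptions remains open. The proof depends on the classification of the finite simple groups through the results that we quote. It also uses the maximality of a point stabiliser, and does not cover the quasiprimitive groups that arise from the normal-basic pregeometries of~\cite{GLPP}.

The difficulty is that the line stabilisers are unknown, so the group does not determine the parameters of the polygon. For planes, both Kantor~\cite{K} and Gill~\cite{Gill} rely on Baer's description of the fixed elements of an involution. For hexagons and octagons an involution was known to fix a point or a line~\cite[Lemma 3.2]{SVM}. Our second theorem gives a description strong enough to take the place of Baer's. It requires no transitivity and has no exceptions.

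\smallskip\noindent
{\bf Some notation:}\quad We identify a polygon with its incidence graph, whose vertices we call \emph{elements}. It has \emph{order} $(s,t)$ if every line has $s+1$ points and every point is on $t+1$ lines. The \emph{fixed substructure} of a group of automorphisms is the subgraph induced on the fixed elements.

\begin{theorem}\label{baer}
Let $\Gamma$ be a finite thick generalised $2m$-gon of order $(s,t)$, where $m\in\{3,4\}$, and let $g\in\Aut\Gamma$ be an involution with fixed substructure $\Delta$. Then $g$ fixes a flag, and one of the following holds.
\begin{itemize}
\item[(i)] $\Delta$ is a thick generalised $2m$-gon.
\item[(ii)] $\Delta$ is a tree lying within distance $m$ of an element $c$ fixed by the centraliser of $g$. If $m=3$, then $\Delta$ contains every element within distance $2$ of $c$.
\item[(iii)] $m=3$, $st$ is odd, and $\Delta$ is obtained from the complete bipartite graph on $s+1$ points and $t+1$ lines by replacing each edge with a path of length $3$.
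\item[(iv)] $m=3$ and, up to duality, $s$ is odd, $t=s^3$, and $\Delta$ is a weak subhexagon of order $(1,s^2)$.
\end{itemize}
\end{theorem}

Cases (i)--(iii) occur in classical hexagons. We do not know whether case (iv) occurs. For the question raised in~\cite{GLPP}, Theorem~\ref{main} has the following consequence.

\begin{corollary}\label{buildings}
Let $\Gamma$ be a finite thick building which, regarded as a pregeometry, is $G$-primitive-basic for some $G$. Then each indecomposable direct summand of $\Gamma$ of rank at least two is the building of a group of Lie type, a projective plane with a prime number of points, a generalised quadrangle, or one of a fixed finite set of hexagons and octagons.
\end{corollary}

\subsection{Outline of the paper}
Section~\ref{prelim} collects facts about polygons and groups of Lie type. In Section~\ref{invs} we prove Theorem~\ref{baer} by computing a trace in two ways, once by counting and once over the $2$-adic integers. Section~\ref{stabs} bounds the Lie rank and reduces the possible point stabilisers to those listed in Proposition~\ref{cases}. In Section~\ref{descent} we eliminate the non-classical cases. There a quaternion subgroup produces a chain of subpolygons, and Theorem~\ref{baer} forces these to shrink faster than the centralisers acting on them allow.

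\section{Preliminaries}\label{prelim}

We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The implied constants are absolute, except that they may depend on a Dynkin type once one has been fixed. The $p$-part of an integer $a$ is $a_p$.

\subsection{Generalised polygons}\label{polys}
A \emph{weak generalised $2m$-gon} is a bipartite graph of diameter $2m$ and girth $4m$ in which every element has valency at least $2$. It is \emph{thick} if every valency is at least $3$. Two elements are \emph{opposite} if they are at distance $2m$. Non-opposite elements are joined by a unique geodesic, while opposite elements $x,y$ are joined by exactly one geodesic through each neighbour of $x$. Automorphisms preserve types. Standard references are~\cite{VM} and~\cite[Section 6.5]{BCN}.

Throughout, $\Gamma$ is a finite thick generalised $2m$-gon of order $(s,t)$, with $m\in\{3,4\}$. Its number of points is
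\[
v=(s+1)\Phi,\qquad\text{where }\ \Phi=1+st+\dots+(st)^{m-1}.
\]
By~\cite{FH}, $(m-2)st=u^2$ for a positive integer $u$. Thus
\begin{equation}\label{factors}
\Phi=(st+u+1)(st-u+1)(st+1)^{m-3},
\end{equation}
and these factors are odd and pairwise coprime. The inequalities of Haemers--Roos and Higman state that $s\leq t^3$ and $t\leq s^3$ if $m=3$, and that $s\leq t^2$ and $t\leq s^2$ if $m=4$. Hence $s$ and $t$ both tend to infinity with $v$, and
\begin{equation}\label{sizes}
s\leq v^{3/11},\qquad t\leq v^{1/3},\qquad s^2t^{m-2}\leq v^{7/11}.
\end{equation}
If $m=3$ then also $s\gtrsim v^{1/9}$. A ball of radius $m$ contains $O(s^2t^{m-2})$ points.

Let $M$ be the matrix whose $(x,y)$-entry, for points $x$ and $y$, is the number of lines containing both. Its eigenvalues are $(s+1)(t+1)$, with the constant vectors as eigenspace, together with $0$, $s+t\pm u$ and, if $m=4$, also $s+t$.

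Write $x\sim y$ if $x$ and $y$ are distinct collinear points. Since $\Gamma$ contains no triangles or quadrangles, we have the following property.
\begin{itemize}
\item[$(*)$] If $x\neq y$ and at least two points $z$ satisfy $x\sim z\sim y$, then $x$, $y$ and all such points $z$ lie on one line.
\end{itemize}
The use of commuting elements in the next lemma comes from~\cite[Lemma 3.2]{SVM}.

\begin{lemma}\label{abelian}
Let $\varepsilon>0$. If $v$ is large enough in terms of $\varepsilon$, then no abelian subgroup of $\Aut\Gamma$ has an orbit consisting of at least $\varepsilon v$ points.
\end{lemma}
\begin{proof}
Suppose that $O=x^Z$ is such an orbit. A line contains on average at least $\varepsilon(s+1)$ points of $O$. By the Cauchy--Schwarz inequality and transitivity on $O$, the point $x$ is collinear with at least $(t+1)(\varepsilon(s+1)-1)>2s$ other points of $O$. Choose $a\in Z$ with $x^a\sim x$, and then $b\in Z$ such that $x^b\sim x$ and $x^b$ is on neither of the lines $xx^a$ and $xx^{a^{-1}}$. The distinct points $x$ and $x^{ab}$ are both collinear with $x^a$ and $x^b$, contrary to $(*)$.
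\end{proof}

\subsection{Fixed substructures}\label{fixed}
A fixed substructure contains the geodesic between any two of its non-opposite elements. It is therefore a set of mutually opposite elements (possibly empty), a tree of diameter at most $2m$, or a weak generalised $2m$-gon; see~\cite[Section 4.4]{VM}. By the structure theorem for weak polygons~\cite[Theorem 1.6.2]{VM}, a weak generalised $2m$-gon which is not thick is one of the following.
\begin{itemize}
\item A complete bipartite graph $K_{a,b}$, with $a,b\geq2$, in which each edge has been replaced by a path of length $m$.
\item The \emph{double} of a thick generalised $m$-gon, obtained by replacing each edge with a path of length $2$.
\end{itemize}

\subsection{Groups of Lie type}\label{lie}
Let $\bX$ be a simple adjoint algebraic group of fixed Dynkin type over $\overline{\mathbb F}_p$. Let $\sigma$ be the Frobenius endomorphism of an $\mathbb F_q$-structure on $\bX$, and put $T=O^{p'}(\bX^\sigma)$. A closed subgroup has \emph{bounded degree} if, in a fixed matrix realisation of $\bX$, it is defined by polynomials of degree $O(1)$. By B\'ezout's theorem such a subgroup has $O(1)$ components. Centralisers have bounded degree, and the property passes to conjugates, intersections, identity components and normalisers.

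If $\bY$ is $\sigma$-stable and of bounded degree, then the order formula for connected groups gives
\begin{equation}\label{orders}
|T\cap\bY|\asymp q^{\dim\bY}\qquad\text{and}\qquad |T\cap\bY|_p\asymp q^{j},
\end{equation}
where $j$ is the dimension of a maximal connected unipotent subgroup of $\bY$. The same estimates hold for any Steinberg endomorphism $\delta$, with $q$ replaced by the real number $q_\delta\geq\sqrt2$ attached to $\delta$. The next lemma is well known, but we include a derivation of the form that we need.

\begin{lemma}\label{maximal}
Let $q$ be large, let $G$ be a primitive permutation group with socle $T$, and let $H=T_x$ for a point $x$. Then one of the following holds.
\begin{itemize}
\item[(a)] $H$ is parabolic.
\item[(b)] $(\bX^\delta)'\leq H\leq\bX^\delta$ for some Steinberg endomorphism $\delta$.
\item[(c)] $H=T\cap\bH$, where $\bH$ is a proper $\sigma$-stable subgroup of bounded degree and $\bH^\circ$ is reductive. Moreover, either $\bH$ is finite, or $\bH^\circ$ is a maximal torus, or $\bK=[\bH^\circ,\bH^\circ]$ is nontrivial and $N_{\bX}(\bK)^\circ=\bH^\circ$.
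\end{itemize}
\end{lemma}
\begin{proof}
Larsen and Pink~\cite[Theorems 0.5 and 0.6]{LP} give a representation of $\bX$, defined over $\mathbb Z$ and depending only on the type, with this property: if every subspace invariant under a finite subgroup $H$ is $\bX$-invariant, then (b) holds. Let $\mathbf E(H)$ be the subgroup of $\bX$ stabilising every $H$-invariant subspace. It is defined by linear equations in this representation, and its formation commutes with inner automorphisms and with the standard Frobenius map. Put $\bH=\bigcap_\gamma\gamma^{-1}(\mathbf E(\gamma(H)))$, where $\gamma$ runs over the at most six standard graph endomorphisms, including the identity. Then $\bH$ contains $H$, has bounded degree, and is invariant under $\sigma$ and under the extensions to $\bX$ of the elements of $G_x$.

If $\bH=\bX$ then (b) holds. Otherwise $T\cap\bH\neq T$ by \eqref{orders}, and so $T\cap\bH=H$ by primitivity. If $\bH^\circ$ is not reductive, then $O_p(H)\neq1$ and (a) follows from the Borel--Tits theorem. Finally, suppose that $\bY\in\{\bH^\circ,\bK\}$ is nontrivial. Then $T\cap N_{\bX}(\bY)$ is a proper $G_x$-invariant subgroup of $T$ containing $H$, so it equals $H$. Comparing orders gives $N_{\bX}(\bY)^\circ=\bH^\circ$, and (c) follows.
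\end{proof}

\section{Involutions of hexagons and octagons}\label{invs}

Throughout this section $g\in\Aut\Gamma$ is an involution, and its fixed substructure $\Delta$ has $f$ points, $f^*$ lines and $F$ flags. The valencies of a fixed element in $\Delta$ and in $\Gamma$ have the same parity.

For any element $x$, the involution $g$ permutes the geodesics between $x$ and $x^g$, and it fixes the midpoint of each geodesic that it preserves. It preserves at least one if $x$ is not opposite $x^g$, or if $x$ has odd valency. In particular,
\begin{equation}\label{cover}
\text{every element of odd valency is within distance $m$ of $\Delta$.}
\end{equation}

\subsection{A trace identity}
Let $f_j$ be the number of points $x$ at distance $2j$ from $x^g$. For $j<m$, counting outwards from the fixed midpoint gives
\begin{equation}\label{fj}
f_0=f,\qquad f_1=(s+1)f^*-F,\qquad f_2=s\big((t+1)f-F\big),
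\end{equation}
and also $f_3=stf_1$ if $m=4$. Define $M_\Delta$ for $\Delta$ in the same way as $M$ was defined for $\Gamma$. Let $\nu$ be the multiplicity of $0$ as a root of the characteristic polynomial of $M_\Delta$ modulo $2$, so that $\nu=0$ if $f=0$. Put $\Psi=\sum_{i=0}^{m-1}s^it^{m-1-i}$.

The first half of the next proof is Higman's trace method, which was applied to polygons in~\cite{Benson,TTV}. The second half is an instance of the Brauer construction for permutation modules~\cite{Broue}. Together they give an equation where the trace method alone gives a congruence.

\begin{lemma}\label{trace}
If $s$ and $t$ are not both even, then
\begin{equation}\label{ident}
(s+1)\Psi\cdot(\nu-1)=\sum_{j=0}^m(-1)^js^{m-j}f_j .
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi$ be the trace of $g$ on $\ker M$. Let $A_j$ be the adjacency matrix of the distance $2j$ relation on points, with valency $\kappa_j$, and put $R=\sum_j(-s)^{-j}A_j$. Given a point $x$, each line has one point nearest to $x$, and its other $s$ points are two steps further away. Hence $MR=0$. As $R$ is a polynomial in $M$, it is a scalar multiple of the projection onto $\ker M$. Comparing diagonal entries of $R$ and $R^2$, we find that the scalar is $\sum_j\kappa_js^{-2j}=(s+1)\Psi/s^m$. So the right side of \eqref{ident} equals $(s+1)\Psi\chi$.

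It remains to show that $\chi=\nu-1$. Let $V$ be the permutation module on points over the $2$-adic integers. Write $V=V_0\oplus V_1$, where both summands are invariant under $M$ and $g$, and where, modulo $2$, the map $M$ is nilpotent on $V_0$ and invertible on $V_1$. By our assumption on $s$ and $t$, the only even eigenvalues of $M$ are $(s+1)(t+1)$ and $0$. Thus $g$ has trace $1+\chi$ on $V_0$.

By the Krull--Schmidt theorem, $V_0$ is a direct sum of trivial and regular modules for $\langle g\rangle$. The trace of $g$ is the number of trivial summands, which is the dimension of $\overline{V_0}$, where $\overline W$ denotes the $\mathbb F_2$-space $C_W(g)/W(1+g)$. Now $\overline V=\overline{V_0}\oplus\overline{V_1}$ has the fixed points as a basis, and $M$ acts on it as $M_\Delta$ modulo $2$. This action is nilpotent on $\overline{V_0}$ and invertible on $\overline{V_1}$. Hence $1+\chi=\nu$.
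\end{proof}

Eliminating $f_m$ by means of $\sum_jf_j=v$, we can rewrite \eqref{ident}. For $m=3$ it becomes
\begin{equation}\label{hex}
\Psi\cdot(\nu-1)=(s^2+st+1)f-(s^2-1)f^*-F-\Phi,
\end{equation}
and here $\Phi-\Psi=(s^2-1)(t^2-1)$. For $m=4$ it becomes
\begin{equation}\label{oct}
\Psi\cdot(\nu-1)=\Phi+(s-1)(s^2+1)f-(s^2-s+1+st)f_1+(s-1)f_2 .
\end{equation}

\subsection{Proof of Theorem \ref{baer}}
We go through the possibilities of Subsection~\ref{fixed} in the next four lemmas.

\begin{lemma}
The involution $g$ fixes a flag.
\end{lemma}
\begin{proof}
If not, then all fixed elements have the same type, and by duality we may assume that $f=F=0$. Then $v$ is even, so $s$ is odd, and Lemma~\ref{trace} applies with $\nu=0$. If $m=3$, then \eqref{hex} gives $\Psi\geq\Phi$, which is false.

Let $m=4$. Then $t$ is even, so a point opposite its image would be at distance $4$ from a fixed point. Hence $f_0=f_2=f_4=0$ and $v=(1+st)f_1$, that is, $f_1=(s+1)(s^2t^2+1)$. Now \eqref{ident} reads $(s+1)\Psi=s^2(s+t)f_1$. Since $\Psi=(s+t)(s^2+t^2)$, we obtain $s^2+t^2=s^2(s^2t^2+1)$, which is also false.
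\end{proof}

\begin{lemma}
If $\Delta$ is a tree, then Theorem~{\em\ref{baer}(ii)} holds.
\end{lemma}
\begin{proof}
Let $c$ be the central vertex of $\Delta$, or an end of its central edge. Then $\Delta$ lies within distance $m$ of $c$, and the centraliser of $g$ fixes $c$.

Let $m=3$. The leaves of $\Delta$ have odd valency in $\Gamma$. Suppose that the neighbours of $c$ have even valency in $\Gamma$. Then all leaves have the same type as $c$, so $\Delta$ lies within distance $2$ of $c$, and an element opposite $c$ violates \eqref{cover}. Thus the elements at odd distance from $c$ have odd valency. If $z$ is at distance $5$ from $c$, then by \eqref{cover} some fixed element is within distance $3$ of both $z$ and $c$. It lies on the geodesic from $c$ to $z$, at distance at least $2$ from $c$. As $z$ is arbitrary, every element within distance $2$ of $c$ is fixed.
\end{proof}

If $\Delta$ is a weak subpolygon which is not thick, then it has an element of valency $2$. So $s$ and $t$ are not both even, and Lemma~\ref{trace} applies.

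\begin{lemma}
If $m=4$ and $\Delta$ is a weak suboctagon, then $\Delta$ is thick.
\end{lemma}
\begin{proof}
Suppose not. As $st$ is even, we may assume by duality that $t$ is even and $s$ is odd. Then every point of $\Delta$ has odd valency, so $\Delta$ is the double of a generalised quadrangle of order $(a,b)$ with $a$ and $b$ even, and the lines of $\Delta$ have valency $2$. Thus
\[
f=(a+b+2)(ab+1),\qquad f^*=(a+1)(b+1)(ab+1),\qquad F=2f^*.
\]
Modulo $2$ we have $M_\Delta=I+A$, where $A$ is the adjacency matrix of the incidence graph of the quadrangle. The eigenvalues of $A$ are $\pm\sqrt{(a+1)(b+1)}$, once each, together with $\pm\sqrt{a+b}$ and $0$. Hence $\nu=2$.

Put $z=s^2+s+1$. Then \eqref{fj} and \eqref{oct} give
\[
\Phi-\Psi=(s-1)(z+st)(f^*-f).
\]
Here $f^*-f=a^2b^2-1$ and $\Phi-\Psi=(s-1)\big(z(t^3-1)+st(t-1)\big)$. It follows that $(z+st)a^2b^2=t^2(zt+s)$, so $(z+st)(zt+s)$ is a square. But
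\[
(z+st)(zt+s)=zs(1+t^2)+(z^2+s^2)t\equiv zs\equiv3\pmod 4,
\]
a contradiction.
\end{proof}

\begin{lemma}
If $m=3$ and $\Delta$ is a weak subhexagon which is not thick, then Theorem~{\em\ref{baer}(iii)} or {\em(iv)} holds.
\end{lemma}
\begin{proof}
Suppose first that $\Delta$ is a subdivision of $K_{a,b}$, whose original vertices are $a$ points and $b$ lines. Both points and lines of valency $2$ occur, so $s,t$ are odd and $a,b$ are even. We have $f=a+ab$, $f^*=b+ab$ and $F=3ab$. Decomposing under $S_a\times S_b$ shows that $M_\Delta$ has characteristic polynomial
\[
(X-1)^{(a-1)(b-1)}(X-a-1)^{b-1}\big(X(X-b-1)\big)^{a-1}\big(X^2-(a+b+1)X+ab\big).
\]
Hence $\nu=a$, and \eqref{hex} becomes
\[
\frac{(s^2-1)(t^2-1)}{ab}+\frac{t^2-1}{b}+\frac{s^2-1}{a}=st-1 .
\]
This holds for $(a,b)=(s+1,t+1)$. The left side is strictly decreasing in $a$ and in $b$, while $a\leq s+1$ and $b\leq t+1$. So there is no other solution, and (iii) holds.

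Otherwise $\Delta$ is the double of a projective plane of order $w$, and by duality we may assume that $\Delta$ has order $(1,w)$. Then $s$ is odd, $f=2(w^2+w+1)$, $f^*=(w+1)(w^2+w+1)$ and $F=2f^*$. The eigenvalues of $M_\Delta$ are $2(w+1)$ and $0$, once each, and the two numbers $w+1\pm\sqrt w$, whose product is odd. Hence $\nu=2$, and \eqref{hex} becomes
\begin{equation}\label{plane}
(s^2+1)(t^2+w^3)=2stw(w+1).
\end{equation}
If $w=t$ this gives $s=1$. So $w<t$, and there is a fixed point $x$ on a non-fixed line $\ell$.

Each of the $st$ other lines $\ell'$ meeting $\ell$ away from $x$ is opposite its image, and $x$ is the midpoint of a $g$-invariant geodesic between them. There are $s+1$ geodesics, so an even number of them are invariant. Their midpoints are mutually opposite, and $\Delta$ has no three mutually opposite points. Thus exactly one fixed point $x'\neq x$ is at distance $3$ from $\ell'$. Conversely, each of the $w^2$ fixed points $x'$ opposite $x$ determines $\ell'$, as the midpoint of the geodesic from $x$ to $x'$ through $\ell$. Therefore $w^2=st$. Substituting $t=w^2/s$ in \eqref{plane} gives $(s^2+1)(w+s^2)=2s^2(w+1)$. Hence $w=s^2$ and $t=s^3$, as in (iv).
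\end{proof}

This completes the proof of Theorem~\ref{baer}.

\subsection{The number of fixed points}

\begin{corollary}\label{fixity}
We have $1\leq f\lesssim v^{7/11}$. Moreover, the number of elements of $\Delta$ tends to infinity with $v$.
\end{corollary}
\begin{proof}
By \eqref{sizes}, the upper bound will follow from $f\lesssim s^2t^{m-2}$. This is clear in cases (ii)--(iv) of Theorem~\ref{baer}, so let $\Delta$ be thick, of order $(a,b)$. Then $f\asymp a^mb^{m-1}$.

Let $x$ be a fixed element with a non-fixed neighbour $y$, and consider the geodesics through $y$ from $x$ to the fixed elements opposite $x$. Suppose that two of them share their first $m+1$ edges. The element at which they part then lies on the unique geodesic between their ends, so it is fixed. It is not opposite $x$, so $y$ is fixed, a contradiction. Thus each of these geodesics is determined by its first $m+1$ edges.

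If $b<t$, we may take $x$ to be a point, and obtain $a^mb^{m-1}\leq s^2t^{m-2}$. If $b=t$, then $a<s$, and taking $x$ to be a line gives $a^{m-1}t^{m-2}\leq s^{m-2}$. For $m=3$ this implies $a^3t^2\leq s^2t$. For $m=4$ it implies $a\leq t$, because $s\leq t^2$, and hence $a^4t^3\leq s^2t^2$.

For the last assertion, if $st$ is even we may assume by duality that $t$ is even, and then \eqref{cover} gives $f+f^*\gtrsim v^{4/11}$. If $st$ is odd, then $m=3$, and \eqref{hex} gives $(s^2+st+1)f\geq(s^2-1)(t^2-1)$.
\end{proof}

\section{Point stabilisers in primitive groups}\label{stabs}

Let $G\leq\Aut\Gamma$ be primitive on points. By~\cite[Theorem 1.2]{BGPPS}, $G$ is almost simple and its socle $T$ is of Lie type. Fix a point $x$ and put $H=T_x$, so that $v=|T:H|$.

\subsection{Groups of large rank}

\begin{lemma}\label{rank}
The Lie rank of $T$ is bounded by an absolute constant.
\end{lemma}
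\begin{proof}
Let $T$ be a classical group over $\mathbb F_q$ whose natural module $V$ has large dimension $n$. For each involution $g\in T$, Corollary~\ref{fixity} shows that $g^T\cap H$ is nonempty and that
\begin{equation}\label{ratio}
v^{4/11}\lesssim v/f=|g^T|/|g^T\cap H| .
\end{equation}
Choosing $g$ to be induced by a linear map $\hat g$ with $\dim[V,\hat g]\leq2$, we get $v\leq q^{O(n)}$.

We apply Aschbacher's theorem~\cite{A}. By~\cite{Lieb}, a non-geometric maximal subgroup has order at most $q^{O(n)}$ or $O((n+2)!)$. The orders of the geometric ones are given in~\cite[Chapter 4]{KL}. These show that an index of at most $q^{O(n)}$ occurs in only two situations.

In the first, $q$ is even and $H=\mathrm O_n^\pm(q)<\mathrm{Sp}_n(q)$. Then $H$ contains a proportion $\asymp 1/q$ of the transvections. In the second, $H$ is the stabiliser of a subspace, or of a pair of subspaces, of bounded dimension or codimension. Then $H$ contains the image of the quasisimple classical group of a subspace of bounded codimension, which is nondegenerate if $V$ carries a form. Choosing $g$ as above inside this subgroup, we have $|g^T|/|g^T\cap H|\leq q^{O(1)}$.

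In both situations \eqref{ratio} gives $v\leq q^{O(1)}$. But $v\geq q^{n-2}$ for large $n$ by~\cite[Theorem 5.2.2]{KL}, so $n$ is bounded.
\end{proof}

Morgan and Popiel~\cite{MP} proved that $T$ is not of type ${}^2B_2$ or ${}^2G_2$, and that $\Gamma$ is classical if $T$ is of type ${}^2F_4$. We may therefore work with the following hypothesis.

\begin{hypothesis}\label{hyp}
The pair $(\Gamma,G)$ runs through a sequence in which $G$ is point-primitive, $m$ is constant and $v\to\infty$. The socle is $T=O^{p'}(\bX^\sigma)$ as in Subsection~{\em\ref{lie}}, where $\bX$ has a fixed Dynkin type with rank $r$, Coxeter number $h$ and $N$ positive roots.
\end{hypothesis}

Note that $q\to\infty$, and that $p$ may vary. We pass to subsequences freely. In particular, we assume that the same case of any finite list of alternatives holds throughout the sequence, and that all dimensions are constant.

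\subsection{Parabolic stabilisers}

\begin{lemma}\label{parabolic}
Assume Hypothesis~{\em\ref{hyp}}, with $H$ parabolic. Then $T$ is $G_2(q)$ or ${}^3D_4(q)$, and $\Gamma$ is the building of $T$.
\end{lemma}
\begin{proof}
Identify parabolic subgroups with simplices of the building of $T$. Let $x\sim y$ and $\ell=xy$. Choose an apartment containing the simplices $T_x$ and $T_y$, realise it in Euclidean space, and take vectors $\xi$ and $\eta$ in the interiors of these two faces. A root subgroup $U_\alpha$ fixes $x$ exactly when $\alpha(\xi)\geq0$, and similarly for $y$.

Suppose that $\alpha(\xi)\alpha(\eta)<0$, and let $Y=\langle U_\alpha,U_{-\alpha}\rangle$. Then $Y_x$ and $Y_y$ are distinct Borel subgroups of $Y$. The group $Y$ is $2$-transitive on its Borel subgroups, of which there are at least four. Indexing the orbits $x^Y$ and $y^Y$ by these subgroups, we have $x_i\sim y_j$ whenever $i\neq j$. By $(*)$ all these points lie on one line, so $Y$ fixes $\ell$.

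It follows that $T_\ell$ contains every $U_\alpha$ with $\alpha(\xi+\eta)\geq0$. It also contains the Cartan subgroup of the apartment. So every line has a parabolic stabiliser, which is proper because $T$ is transitive on points.

Now repeat the argument with the simplices $T_x$ and $T_\ell$. If a wall strictly separated them, we would obtain two points lying on two common lines. So no wall does, and the simplices lie in a common chamber. In other words, every flag of $\Gamma$ is fixed by a Borel subgroup.

Fix a Borel subgroup $B\leq H$, and write $H=P_J$, where $J$ is a set of simple reflections. Every line on $x$ is $H$-conjugate to a line on $x$ fixed by $B$. Let $\ell$ be such a line, with stabiliser $P_K$. Every point of $\ell$ is $P_K$-conjugate to a point fixed by $B$, and the only such point is $x$. So the point set of $\ell$ is $x^{P_K}$. Hence $K\not\subseteq J$, and $K$ determines $\ell$.

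If $J\subseteq K$ for all these lines, then $t+1\leq2^r$, whereas $t\to\infty$. So for some $\ell$ there are $j\in J\setminus K$ and $k\in K\setminus J$. The dihedral group $\langle j,k\rangle$, of order $2m_{jk}$, moves the flag $(x,\ell)$ around a closed non-backtracking walk of length $2m_{jk}$ in $\Gamma$. Thus $m_{jk}\geq6$, and $T$ is $G_2(q)$ or ${}^3D_4(q)$. Moreover $J=\{j\}$, and $\{k\}$ is the only possibility for $K$. Therefore $\Gamma$ is the building of $T$.
\end{proof}

\subsection{Non-parabolic stabilisers}
Assume Hypothesis~\ref{hyp}, with $H$ not parabolic. In case (b) of Lemma~\ref{maximal} put $Q=q/q_\delta$ and $\rho=r$. In case (c) put $Q=q$ and $\rho=r-\rk\bH$. By \eqref{orders} there are integers $d$ and $k$ such that
\begin{equation}\label{dk}
v\asymp Q^d,\qquad v_p\asymp Q^k,\qquad d=2k+\rho .
\end{equation}
In particular $Q\to\infty$ and $d>0$. We also have
\begin{equation}\label{cox}
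d\geq(h+1)\rho .
\end{equation}
In case (b) this holds because $d=\dim\bX=(h+1)r$. In case (c), each simple factor of $\bH^\circ$ has Coxeter number at most $h$, as one sees by applying Zsigmondy's theorem to the group orders over a large splitting field. So $\dim\bH\leq(h+1)\rk\bH$, which gives \eqref{cox}.

\begin{lemma}\label{prime}
We have $v_p\gtrsim v^{1/3}$ and $\Phi_p\lesssim st$. The prime $p$ is odd, does not divide $st$, and divides at most one of $s+1$ and $t+1$. If $m=3$, then $p>3$.
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{dk} and \eqref{cox}, as $h\geq2$, and the second follows from \eqref{factors}. Since $s\leq v^{3/11}$, we have $\Phi_p\to\infty$. Now $\Phi$ is odd and prime to $st$, and it is not divisible by $9$ when $m=3$. Finally, if $p$ divided both $s+1$ and $t+1$, then $\Phi\equiv m\not\equiv0\pmod p$.
\end{proof}

\begin{lemma}\label{unipotent}
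Suppose that Lemma~{\em\ref{maximal}(c)} holds with $\bK\neq1$. Then $p$ does not divide $s+1$.
\end{lemma}
\begin{proof}
Let $\bU\bS$ be a $\sigma$-stable Borel subgroup of $\bH^\circ$, with unipotent radical $\bU$ and $\sigma$-stable maximal torus $\bS$. Put $U=\bU^\sigma$ and $\bN=N_{\bX}(\bU)$. The group $\bU$ is the identity component of the intersection of $\bH$ with a maximal unipotent subgroup of $\bX$, so $\bU$ and $\bN$ have bounded degree.

\smallskip\noindent
{\em Claim}: The number of points fixed by $U$ tends to infinity, and its $p'$-part is bounded.

\smallskip\noindent
{\em Proof of claim}: If $U^y\leq H$ with $y\in T$, then $\bU^y\leq\bH$, by \eqref{orders} applied to $\bU^y\cap\bH$. So $\bU^y$ is $H$-conjugate to $\bU$. It follows that $U$ fixes exactly $|T\cap\bN:H\cap\bN|$ points. Since $k>0$, the group $\bU$ is not a maximal unipotent subgroup of $\bX$, so $\bN$ contains a unipotent subgroup of larger dimension. It therefore suffices to prove that $\bN^\circ=R_u(\bN)\bS$.

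As $\bH^\circ$ is reductive, $\bX/\bH$ is affine~\cite{R}. Hence $\bH$ is the stabiliser of a vector $w$ in a rational left $\bX$-module $W$. Let $\lambda$ be the sum of the positive coroots of $\bK$. The weights on the space $W^{\bU}$ of $\bU$-fixed vectors are dominant for $\bK$. So $\lambda$ has non-negative weights on $W^{\bU}$, and a vector of $\lambda$-weight zero in $W^{\bU}$ is fixed by a Borel subgroup of $\bK$, and hence by $\bK$.

Let $\mathbf P$ consist of the $y\in\bN^\circ$ such that $\lambda(a)y\lambda(a)^{-1}$ has a limit as $a\to\infty$. This is a connected subgroup, and it maps onto a parabolic subgroup of $\bN^\circ/R_u(\bN)$; see~\cite[Section 2.1]{CGP}. For $y\in\mathbf P$, the vector $yw$ lies in $W^{\bU}$ and $\lambda(a)yw$ has a limit as $a\to\infty$. So $yw$ has $\lambda$-weight zero and is fixed by $\bK$. Thus $y^{-1}\bK y\leq\bH$, and $y$ normalises $\bK$. By Lemma~\ref{maximal}(c), $\mathbf P\leq\bH^\circ\cap\bN=\bU\bS$. Since $\bU\leq R_u(\bN)$, the image of the torus $\bS$ contains a parabolic subgroup of the reductive group $\bN^\circ/R_u(\bN)$. It is therefore the whole group, and the claim is proved.

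\smallskip
Now suppose that $p$ divides $s+1$. By Lemma~\ref{prime}, $p$ does not divide $t(t+1)$, so each point fixed by $U$ is on at least two fixed lines. Hence the fixed substructure of $U$ is connected, and the number of fixed points on each fixed line is a positive multiple of $p$. It is thus a weak subpolygon whose lines have valency at least $3$, so it is thick or it is a double.

If it is thick, then by \eqref{factors} its number of points has two unbounded coprime divisors. The same is true if it is the double of a plane of order $a$, with $(a+1)(a^2+a+1)$ points. If it is the double of a quadrangle of order $(a,b)$, then it has $(a+1)(b+1)(ab+1)$ points, and $ab+1\equiv2\pmod p$. Each case contradicts the claim.
\end{proof}

The next proposition lists the possibilities that remain.

\begin{proposition}\label{cases}
Under Hypothesis~{\em\ref{hyp}}, one of the following holds.
\begin{itemize}
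\item[(i)] $T$ is $G_2(q)$ or ${}^3D_4(q)$, and $\Gamma$ is the building of $T$.
\item[(ii)] Either Lemma~{\em\ref{maximal}(b)} holds, or Lemma~{\em\ref{maximal}(c)} holds with $\bH$ finite.
\item[(iii)] $m=3$, Lemma~{\em\ref{maximal}(c)} holds, $d\leq2N$, and $C_{\bH}(g)^\circ$ is a torus (possibly trivial) for every involution $g\in H$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma~\ref{parabolic} we may assume that Lemma~\ref{maximal}(c) holds with $\dim\bH>0$. If $\bH^\circ$ is a maximal torus, then $d=2N$ and $v^{1/2}\asymp v_p\lesssim s^2t$. This is impossible when $m=4$, as then $v\asymp s^4t^3$. So (iii) holds.

Suppose now that $\bK\neq1$. By Lemmas~\ref{prime} and~\ref{unipotent}, $v^{1/3}\lesssim v_p=\Phi_p\lesssim st$. As $v\asymp s(st)^{m-1}$, this forces $m=3$. Then \eqref{dk} gives
\[
q^{2k+\rho}\asymp s(st)^2\gtrsim s\,q^{2k},
\]
so $v^{1/9}\lesssim s\lesssim q^\rho$ and $d\leq9\rho$.

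If $d=9\rho$, then $st\asymp v_p\asymp q^{4\rho}$. By \eqref{factors}, one of the numbers $u^2\pm u+1$ is then a bounded multiple of $v_p$, and we may assume that it equals $cq^{4\rho}$ for a fixed rational $c>0$. This gives infinitely many integral points on the curve $Y^2=4cX^{4\rho}-3$. The curve has positive genus, so this contradicts Siegel's theorem~\cite{Siegel}.

Thus $d<9\rho$, and $h\leq7$ by \eqref{cox}. So $\bX$ has type $A_r$ with $r\leq6$, or $B_2$, $B_3$, $C_3$, $D_4$ or $G_2$. The maximal subgroups of the corresponding almost simple groups are listed in~\cite[Chapter 8]{BHR}. For $p>3$, those with $\bK\neq1$ and $d<9\rho$ are shown in Table~\ref{small}.

\begin{table}[ht]
\begin{tabular}{|c|cccccccc|}
\hline
$\bX$ & $A_2$ & $B_2$ & $A_4$ & $A_3$ & $A_5$ & $B_3$ & $D_4$ & $D_4$\\
$\bH^\circ$ & $A_1$ & $A_1$ & $B_2$ & $B_2$ & $C_3$ & $G_2$ & $B_3$ & $G_2$\\
\hline
$d$ & $5$ & $7$ & $14$ & $5$ & $14$ & $7$ & $7$ & $14$\\
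\hline
\end{tabular}
\medskip
\caption{The stabilisers with $\bK\neq1$ and $d<9\rho$.}\label{small}
\end{table}

In the first two cases $\bH^\circ$ is irreducible on the natural module, so it has trivial centraliser in $\bX$. An involution of $H$ therefore acts nontrivially on this group of type $A_1$, and (iii) holds.

In the third case $H$ contains an involution with eigenvalues $-1,-1,-1,-1,1$. Its centralisers in $\bX$ and $\bH$ have dimensions $16$ and $6$, so it fixes $\gtrsim q^{10}$ points. Since $v\asymp q^{14}$, this contradicts Corollary~\ref{fixity}.

In the other five cases, a proper subgroup of $K=O^{p'}(\bK^\sigma)$ has index $\gtrsim q^3$ if $\bK$ has type $B_2$, and index $\gtrsim q^5$ otherwise. On the other hand $s,t\lesssim q^{d/3}$ by \eqref{sizes}. So $K$ fixes every line on $x$, and every point on these lines. Let $x^y\neq x$ be such a point, with $y\in T$. Then $\bK\leq\bH^y$ by \eqref{orders}, so $y$ normalises $\bK$. By primitivity $y\in H$, a contradiction.
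\end{proof}

\section{Cases (ii) and (iii) of Proposition \ref{cases}}\label{descent}

The aim of this section is the following result.

\begin{proposition}\label{none}
Cases {\em(ii)} and {\em(iii)} of Proposition~{\em\ref{cases}} do not occur.
\end{proposition}

We assume that one of these cases holds, and refer to them simply as (ii) and (iii). Recall that $p$ is odd.

Choose a $\sigma$-stable maximal torus in a $\sigma$-stable Borel subgroup of $\bX$. Let $\beta$ be the highest root, let $\bL$ be generated by the root subgroups for $\pm\beta$, and put $L=O^{p'}(\bL^\sigma)\leq T$. Then $L\cong\SL_2(q)$, except that $L=T=\PSL_2(q)$ if $r=1$. Let
\[
1=E_0\leq E_1<E_2<E_3
\]
be the image in $L$ of a chain $1<C_2<C_4<Q_8$ of subgroups of $\SL_2(q)$. Thus $E_1=1$ only if $r=1$.

Let $n$ be the number of positive roots orthogonal to $\beta$. From Table~\ref{roots} we read off that
\begin{equation}\label{Nn}
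r\leq n+2\qquad\text{and}\qquad N\leq3(n+1).
\end{equation}
Also $n=0$ only for $A_1$ and $A_2$, and $n=1$ only for $A_3$, $B_2$ and $G_2$.

\begin{table}[ht]
\begin{tabular}{|ccc||ccc|}
\hline
$\bX$ & $N$ & $n$ & $\bX$ & $N$ & $n$\\
\hline\hline
$A_r$ & $r(r+1)/2$ & $(r-1)(r-2)/2$ & $G_2$ & $6$ & $1$\\
$B_r$, $r\geq2$ & $r^2$ & $(r-2)^2+1$ & $F_4$ & $24$ & $9$\\
$C_r$, $r\geq3$ & $r^2$ & $(r-1)^2$ & $E_6$ & $36$ & $15$\\
$D_r$, $r\geq4$ & $r(r-1)$ & $(r-2)(r-3)+1$ & $E_7$ & $63$ & $30$\\
 & & & $E_8$ & $120$ & $63$\\
\hline
\end{tabular}
\medskip
\caption{The values of $N$ and $n$.}\label{roots}
\end{table}

Put $\bC_i=C_{\bX}(E_i)^\circ$ and $c_i=\dim\bC_i$. Every root $\alpha\neq\pm\beta$ satisfies $\langle\alpha,\beta^\vee\rangle\in\{0,\pm1\}$. Hence $\bC_3$ is reductive of rank $r-1$ with $n$ positive roots, $\bC_1$ is the central product $\bL\bC_3$, and $\bC_2$ is the product of $\bC_3$ with a maximal torus of $\bL$. Thus
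\[
c_0=2N+r,\qquad c_1=2n+r+2,\qquad c_2=2n+r,\qquad c_3=2n+r-1 .
\]
For $i\geq1$ let $n_i$ be the number of positive roots of $\bC_i$, so that $n_1=n+1$ and $n_2=n_3=n$. Let $\Delta_i$ be the fixed substructure of $E_i$, and let $\Omega_i$ be its set of points.

\begin{lemma}\label{orbits}
For $1\leq i\leq3$, the group $C_T(E_i)$ has $O(1)$ orbits on $\Omega_i$. The length of each orbit has $p$-part $\asymp Q^{n_i}$, and is $\asymp Q^e$ for an integer $e$ with $2n_i\leq e\leq c_i$. In case {\em(ii)} we have $e=c_i$.
\end{lemma}
\begin{proof}
The number of orbits is at most the number of $H$-classes of homomorphisms $E_i\to H$. Since $p$ is odd, a Sylow $2$-subgroup $S$ of $H$ is a monomial group of bounded dimension. So it has an abelian normal subgroup $S_0$ of bounded rank and bounded index. There are $O(1)$ homomorphisms $E_i\to S/S_0$, and the lifts of each to $S$ fall into at most $|H^1(E_i,S_0)|=O(1)$ classes. This proves the first assertion.

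The orbit of $y\in\Omega_i$ has length $|C_T(E_i):C_{T_y}(E_i)|$, which we estimate by \eqref{orders}. If $\bH$ is finite, then $T_y$ has bounded order. If Lemma~\ref{maximal}(b) holds, then $C_{\bX}(E_i)$ is stable under the conjugate of $\delta$ belonging to $y$, so $C_{T_y}(E_i)$ has order $\asymp q_\delta^{c_i}$ and $p$-part $\asymp q_\delta^{n_i}$. In case (iii), $C_{T_y}(E_i)$ agrees up to bounded index with the group of rational points of a torus of $\bC_i$. (This is also true when $E_1=1$, since then $r=1$ and $\bH^\circ$ is a torus.) The remaining assertions follow.
\end{proof}

Whenever $\Omega_i$ is nonempty, we may now write $|\Omega_i|\asymp Q^{d_i}$ with $d_i$ an integer. Here $d_0=d$, and in case (ii) we have $d_i=c_i$ for every $i$. By \eqref{Nn},
\begin{equation}\label{dbound}
d_i\leq c_1\leq3n+4\qquad\text{for } i\geq1 .
\end{equation}

\begin{lemma}\label{moves}
If $i\in\{1,2\}$ and $\Omega_i$ is nonempty, then $\Omega_{i+1}\neq\Omega_i$.
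\end{lemma}
\begin{proof}
In case (ii) this holds because $c_{i+1}<c_i$. In case (iii), suppose that $\Omega_{i+1}=\Omega_i$. Then $L$ preserves $\Omega_i$. For $i=1$ this is because $L$ centralises $E_1$. For $i=2$ it is because $N_L(E_2)$ is a maximal subgroup of $L$ not containing $N_L(E_3)$, and both normalisers preserve $\Omega_i$. The kernel of $L$ on $\Omega_i$ contains the non-central subgroup $E_2$, so $L$ fixes a point $y\in\Omega_1$. This is impossible, since $C_{T_y}(E_1)$ has an abelian subgroup of bounded index.
\end{proof}

\begin{lemma}\label{chain}
The substructures $\Delta_1$ and $\Delta_2$ are thick generalised $2m$-gons whose numbers of points tend to infinity. If $n\geq1$, then the same is true of $\Delta_3$, and
\[
2n\leq d_3\leq\tfrac7{11}d_2,\qquad d_2\leq\tfrac7{11}d_1 .
\]
\end{lemma}
\begin{proof}
We argue inductively, starting from $\Delta_0=\Gamma$, or from $\Delta_1=\Gamma$ if $r=1$. Suppose that $\Delta_i$ is thick, of order $(s_i,t_i)$, and that $|\Omega_i|\to\infty$, where $i\leq2$, and $i\leq1$ if $n=0$. Then $E_{i+1}$ induces an involution on $\Delta_i$, by Lemma~\ref{moves} or by the faithfulness of $T$. This involution has fixed substructure $\Delta_{i+1}$ and is centralised by $C_T(E_{i+1})$. By Corollary~\ref{fixity} and Lemma~\ref{orbits}, it suffices to exclude parts (ii), (iii) and (iv) of Theorem~\ref{baer}.

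\smallskip\noindent
{\em Parts (ii) and (iii) of Theorem~\ref{baer}.}\quad Here $C_T(E_{i+1})$ preserves a nonempty set of at most $s_i+1$ points of $\Delta_{i+1}$. Indeed we may take the point $c$, or the fixed points on the line $c$, or the $s_i+1$ original points of the complete bipartite graph. By \eqref{sizes}, one of its orbits on $\Omega_{i+1}$ has exponent $e\leq3d_i/11$.

In case (ii) this says that $c_{i+1}\leq3c_i/11$. However $c_i\leq3c_{i+1}$, by \eqref{Nn} if $i=0$ and by inspection otherwise.

In case (iii) it gives $d_i\geq\frac{22}3n_{i+1}$. If $i=0$, this contradicts $d_0\leq2N\leq6(n+1)$. If $i\geq1$ and $n\geq1$, it contradicts \eqref{dbound}. There remains $i=1$ and $n=0$. Then $d_1\leq3$, since $d_1=d_0\leq2$ in type $A_1$, and $d_1\leq\frac7{11}d_0\leq\frac{42}{11}$ in type $A_2$. As $m=3$, Theorem~\ref{baer} provides a $C_T(E_2)$-invariant subset of $\Omega_2$ of size exactly $s_1+1$ or $s_1(t_1+1)$. By Lemma~\ref{orbits}, one of $s_1$ and $s_1t_1$ is therefore $\asymp q^j$ for some integer $j$. Since $s_1(s_1t_1)^2\asymp q^{d_1}$, in either event $s_1$ is within a constant factor of an integral power of $q$. But $s_1\to\infty$, while $s_1\lesssim q^{9/11}$ by \eqref{sizes}. This is a contradiction.

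\smallskip\noindent
{\em Part (iv) of Theorem~\ref{baer}.}\quad Here $m=3$ and $\{s_i,t_i\}=\{a,a^3\}$ for some $a$. We have
\begin{align*}
|\Omega_i|&=(a+1)(a^2+a+1)(a^2-a+1)^{\epsilon}(a^4-a^2+1),\\
|\Omega_{i+1}|&=b\,(a^2+a+1)(a^2-a+1),
\end{align*}
where $(\epsilon,b)$ is $(1,2)$ or $(2,a^2+1)$. Accordingly $(d_i,d_{i+1})$ is $(9j,4j)$ or $(11j,6j)$, where $a\asymp Q^j$. As $d_i$ and $d_{i+1}$ are positive integers, so is $j$. Hence $\dim\bX\geq9$, and so $n\geq1$.

By \eqref{dk} and Lemma~\ref{orbits}, $p$ divides both $|\Omega_i|$ and $|\Omega_{i+1}|$. Also $p>3$, so $p$ divides at most one of the five numbers $a+1$, $a^2+1$, $a^2\pm a+1$ and $a^4-a^2+1$. It therefore divides one of $a^2\pm a+1$, and
\[
|\Omega_i|_p\lesssim Q^{2\epsilon j},\qquad |\Omega_{i+1}|_p\lesssim Q^{2j}.
\]
If $i=0$, this gives $k\leq4d/11$. But $h\geq3$, so \eqref{dk} and \eqref{cox} give $k\geq3d/8$, a contradiction. If $i\geq1$, then $n=n_{i+1}\leq2j$ by Lemma~\ref{orbits}, and \eqref{dbound} gives $d_i\leq3n+4\leq6j+4$. This forces $\epsilon=j=1$, $d_i=9$ and $n=2$. Moreover $i=1$, since otherwise $d_i\leq\frac7{11}d_1<9$. But now $n_1=3>2\epsilon j$, contrary to Lemma~\ref{orbits}.
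\end{proof}

\begin{proof}[Proof of Proposition \ref{none}]
If $n=0$, then $\bC_2$ is a torus. By Lemma~\ref{orbits}, the abelian group $T\cap\bC_2$ has boundedly many orbits on the points of $\Delta_2$. This contradicts Lemmas~\ref{abelian} and~\ref{chain}.

Let $n\geq1$. In case (ii), Lemma~\ref{chain} gives $c_3\leq\frac7{11}(c_3+1)$, which is false because $c_3\geq3$. In case (iii), Lemma~\ref{chain} and \eqref{dbound} give $2n\leq\frac{49}{121}(3n+4)$, so $n\leq2$. If $n=2$, then $d_1\leq10$, so $d_2\leq6$ and $d_3\leq3<2n$, a contradiction.

Thus $n=1$. Then $d_3\geq2$, so $d_2\geq4$ and $d_1\geq7$. As $c_1=r+4$, the group $\bX$ has type $A_3$ and $d_1=c_1$. By the proof of Proposition~\ref{cases}, $\bH^\circ$ is then a maximal torus. The equality $d_1=c_1$ means that some involution of $H$ has finite centraliser in $\bH^\circ$, and so acts as $-1$ on its character group. But the Weyl group of type $A_3$ does not contain $-1$.
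\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is a sequence of counterexamples with $v\to\infty$. By~\cite{BGPPS}, \cite{MP} and Lemma~\ref{rank}, some subsequence satisfies Hypothesis~\ref{hyp}. By Propositions~\ref{cases} and~\ref{none}, it contains a pair for which $T$ is $G_2(q)$ or ${}^3D_4(q)$ and $\Gamma$ is classical. This pair is not a counterexample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{buildings}]
The indecomposable summands of a building are its irreducible components. By~\cite[Theorem 1.1]{GLPP}, the group induced on each summand is faithful and primitive on the elements of each type. A summand of rank at least three is the building of a group of Lie type~\cite{T74}. A summand of rank two is a projective plane or a generalised quadrangle, hexagon or octagon~\cite{FH}. The result now follows from Kantor's theorem~\cite{K}, stated in the introduction, and Theorem~\ref{main}.
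\end{proof}

\end{document}
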